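\documentclass[reqno, 11pt]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bt}{\bm{t}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\ff}{\bm{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\ve}{\varepsilon}
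\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cork}{corank}
\DeclareMathOperator{\vol}{vol}

\title[Determinantal hypersurfaces]{The Manin--Peyre conjecture for\\ determinantal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture over $\QQ$ for the hypersurface cut out by the determinant of a general $d\times d$ matrix of linear forms in $n$ variables, when $d\ge 3$ and $d(d+1)/2\le n\le d^2$. This includes general determinantal cubic fourfolds, which lie on the square-root barrier. We also treat an explicit family of cubic fourfolds left open by Browning, Munshi and Wang. The proof is unconditional and uses the geometry of numbers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The conjecture of Manin and Peyre \cite{FMT,Pey} predicts the number of rational points of bounded height on a Fano variety. For the hypersurface defined by a form $F\in\ZZ[x_1,\dots,x_n]$ of degree $d<n$, it concerns the growth of
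\[
N(B)=\#\{\x\in\ZZ^n: \|\x\|\le B,\ F(\x)=0\},
\]
where $\|\cdot\|$ is a fixed norm on $\RR^n$. Birch \cite{Bir} obtained an asymptotic formula when the locus $\nabla F=\bm 0$ has codimension greater than $(d-1)2^d$. Much less is known when there are few variables or many singularities.

Cubic forms in six variables lie exactly on the square-root barrier of the circle method. No smooth cubic fourfold has been treated unconditionally, although Wang \cite{Wan} has handled the Fermat cubic under hypotheses that include the Ratios Conjecture. The conjecture is known for some individual singular fourfolds. These include the toric cubic $x_1x_2x_3=y_1y_2y_3$ \cite{BT}, the cubic $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$ of Blomer, Br\"udern and Salberger \cite{BBS}, and the chordal cubic, by work of Schmidt \cite{Sch95} and Derenthal \cite{Der}. Most recently, Browning, Munshi and Wang \cite{BMW} used the circle method to settle the case $c_1=c_2=0$ of
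\begin{equation}\label{eq:BMW}
F=x_1y_1^2+x_2y_2^2+x_3y_3^2-c_1x_1x_2x_3-c_2y_1y_2y_3.
\end{equation}
In the discussion after \cite[Example 1.3]{BMW} they suggest that the case $c_1(c_1c_2^2-4)\neq0$ may be particularly hard, and they predict a main term of order $B^3\log B$ when this quantity is a non-zero square.

The subject of this paper is the class of forms
\[
F(\x)=\det M(\x),\qquad M(\x)=x_1M_1+\dots+x_nM_n,
\]
where $M_1,\dots,M_n$ are linearly independent $d\times d$ integer matrices. Here the locus $\nabla F=\bm0$ has codimension at most $4$, so that Birch's theorem never applies. Katznelson \cite{Kat} found the asymptotic behaviour of $N(B)$ for the space of all matrices, and Eskin and Katznelson \cite{EK} treated the space of symmetric matrices. Both spaces carry an action of a large group, and no such action is available for a general $M$.

Let $\sigma_\infty$ and $\sigma_p$ be the measures of the sets of non-singular zeros of $F$ in $\{\x\in\RR^n:\|\x\|\le1\}$ and in $\ZZ_p^n$, with respect to the Leray form $d\x/dF$. Put $\Sg=\prod_p(1-p^{-1})\sigma_p$.

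\begin{theorem}\label{thm:general}
Let $d\ge3$ and $d(d+1)/2\le n\le d^2$. There is a non-empty Zariski open set of tuples $(M_1,\dots,M_n)$ such that, for every integral tuple in this set and every norm, we have $0<\sigma_\infty\Sg<\infty$ and
\begin{equation}\label{eq:main}
N(B)=(d-1)\,\sigma_\infty\Sg\,B^{n-d}\log B+O(B^{n-d}\log\log B)
\end{equation}
as $B\to\infty$.
\end{theorem}

We check in \S~\ref{sec:peyre} that \eqref{eq:main} gives the Manin--Peyre conjecture for a small resolution of the hypersurface. The conditions that we actually need on $M$ are recorded in Hypothesis~\ref{hyp}. For cubic fourfolds they are easy to state. Let $W$ be the $\Qb$-span of $M_1,\dots,M_n$, and let $W^\perp$ be its orthogonal complement under the pairing $\langle M,Y\rangle=\sum_{i,j}M_{ij}Y_{ij}$.

\begin{theorem}\label{thm:cubic}
Let $(d,n)=(3,6)$ and put $Y(\bt)=t_1Y_1+t_2Y_2+t_3Y_3$, where $Y_1,Y_2,Y_3$ is a basis of $W^\perp$. Then \eqref{eq:main} holds under the following assumptions.
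\begin{enumerate}
\item The ternary cubic form $\det Y(\bt)$ does not vanish identically.
\item Specialising any one of the three arguments of $\bu^\tr Y(\bt)\bw$ to a non-zero vector in $\Qb^3$ leaves a bilinear form of rank at least $2$.
\end{enumerate}
Both assumptions are met if the plane cubic $\det Y(\bt)=0$ is smooth.
\end{theorem}

When the plane cubic is smooth, the singular locus of the fourfold is birational to it. Thus Theorem~\ref{thm:cubic} covers infinitely many geometrically distinct cubic fourfolds. When the plane cubic is a triangle we meet the forms \eqref{eq:BMW}, and confirm the prediction made in \cite{BMW}.

\begin{corollary}\label{cor:BMW}
Let $c_1,c_2\in\QQ$ be such that $c_1(c_1c_2^2-4)$ is a non-zero square. Then the form \eqref{eq:BMW} satisfies
\[
N(B)=2\sigma_\infty\Sg\,B^3\log B+O(B^3\log\log B).
\]
If $F=x_1y_1^2+x_2y_2^2+x_3y_3^2+x_1x_2x_3$, then $\Sg=1/\zeta(3)$.
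\end{corollary}

\medskip

As in \cite{Kat}, we sort the zeros of $F$ according to a primitive vector $\bv$ in the kernel of $M(\x)$. For fixed $\bv$, the vectors $\x$ form a lattice of rank $n-d$ whose determinant has order $|\bv|^d$. A volume approximation can only be expected when $|\bv|^d\le B^{n-d}$, whereas $|\bv|$ may be as large as $B^{d-1}$. The proof has four further ingredients.
\begin{enumerate}
\item Either the kernel of $M(\x)$ or the kernel of its transpose has height $O(B^{(d-1)/2})$, and we always use the smaller one. (Switching between two fibrations is a familiar device; see \cite{BHB20}, for example.) This brings us just within range when $n\ge d(d+1)/2$.
\item We prove no equidistribution statement for the shapes of the lattices. Instead we note that an unusually short lattice vector is itself a zero of $F$ of smaller height. This leads to an inequality between $N(B)$ and $N(B/T)$ which contracts once $T$ is a large constant, rather in the spirit of the integral inequalities of Eskin, Margulis and Mozes \cite{EMM}.
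\item A matrix of corank at least $2$ belongs to many of the lattices, and when $n=d(d+1)/2$ we cannot afford to lose a logarithm in accounting for this. In \S~\ref{sec:deep} we run the contraction argument for every corank, by descending induction.
\item To see that the two kernels are rarely both small, we use the uniform geometric sieve of Browning and Heath-Brown \cite{BHB21}.
\end{enumerate}

\section{Background}

We write $|\cdot|$ for the Euclidean norm. Implied constants may depend on $M$ and on $\|\cdot\|$, and hence on $d$ and $n$. Since $\sigma_\infty$ is homogeneous of degree $n-d$ in the radius of the ball, we may rescale the norm and assume that $|\x|\le\|\x\|$. Let $\mathcal B=\{\x\in\RR^n:\|\x\|\le1\}$.

\subsection*{Lattices}

Let $\Lambda$ be a Euclidean lattice of rank $j\le n$, with successive minima $\lambda_1\le\dots\le\lambda_j$. We recall from \cite{Cas} that $\det\Lambda\asymp\lambda_1\cdots\lambda_j$ and that the dual lattice has minima of order $\lambda_j^{-1},\dots,\lambda_1^{-1}$. Moreover, $\Lambda$ has a \emph{reduced basis} $\bb_1,\dots,\bb_j$, for which $|\sum y_i\bb_i|\asymp\max|y_i|\lambda_i$. For $L>0$ put
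\[
\phi_\Lambda(L)=\#\{\x\in\Lambda:|\x|\le L\},\qquad
E_\Lambda(L)=\prod_{i<j}\max\{1,L/\lambda_i\}.
\]
Then $\phi_\Lambda(L)\asymp\prod_{i\le j}\max\{1,L/\lambda_i\}$. For any $T\ge1$ we therefore have
\begin{equation}\label{eq:scale0}
\phi_\Lambda(L)\ll T^j\phi_\Lambda(L/T)
\end{equation}
and, if $j\ge1$,
\begin{equation}\label{eq:scale1}
\phi_\Lambda(L)\ll\frac{L^j}{\det\Lambda}+E_\Lambda(L),\qquad
E_\Lambda(L)\ll T^{j-1}\phi_\Lambda(L/T).
\end{equation}

We use Davenport's lemma \cite{Dav} for compact regions in $\RR^j$ that are either convex or defined by $O(1)$ polynomial inequalities of bounded degree. It states that the number of integer points differs from the volume by $O(1+\mu)$, where $\mu$ is the largest volume of a projection to a proper coordinate subspace. Applied in a reduced basis of $\Lambda\subset\ZZ^n$, it gives
\begin{equation}\label{eq:dav}
\#\{\x\in\Lambda:\|\x\|\le L\}
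=\frac{\vol(\mathcal B\cap\RR\Lambda)}{\det\Lambda}L^j+O(E_\Lambda(L)).
\end{equation}

The height of a subspace $U\subset\QQ^d$ is $H(U)=\det(U\cap\ZZ^d)$. It equals the norm of the primitive Pl\"ucker vector of $U$, and $H(U)=H(U^\perp)$.

\subsection*{Sublattices}

Let $\nu_r(K,D)$ be the number of primitive sublattices of a lattice $K$ that have rank $r$ and determinant at most $D$. We need an upper bound that is uniform in $K$ and loses nothing in the leading terms. The induction below is modelled on Schmidt's work \cite{Sch68}.

\begin{lemma}\label{lem:sub}
Let $K$ have rank $s\le d$, and write $H_i=\lambda_1\cdots\lambda_i$, with $H_0=1$. Put $\ve_0=0$ and $\ve_i=1/d$ for $i\ge1$. For $0\le r\le s$ and $D>0$ we have
\[
\nu_r(K,D)\ll1+\sum_{0\le i<r<t\le s}\Theta_{i,t},\qquad
\Theta_{i,t}=\frac{D^{t-i}}{H_i^{t-r}H_t^{r-i}}\Bigl(\frac{D}{H_r}\Bigr)^{\ve_i}.
\]
\end{lemma}

\begin{proof}
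We argue by induction on $s$, the cases $r=0$ and $r=s$ being trivial. The statement is invariant under rescaling $K$, so assume that $\lambda_1=1$. We may also assume that $D\gg H_r$, since otherwise there is nothing to count. Let $\bb\in K$ have length $1$ and let $K'$ be the orthogonal projection of $K$ to $\bb^\perp$. We have $\lambda_i(K')\le\lambda_{i+1}$ and $\det K'=\det K$, whence $\lambda_i(K')\asymp\lambda_{i+1}$.

The sublattices that contain $\bb$ are counted by $\nu_{r-1}(K',D)$. By induction this is $O(1+\sum_{1\le i<r<t\le s}\Theta_{i,t})$.

Any other primitive sublattice $\Gamma$ of rank $r$ projects injectively into a primitive sublattice $\Gamma'\subset K'$ of rank $r$, with $\det\Gamma'\le\det\Gamma\le D$. Fix $\Gamma'$ and let $K_1\subset K$ be its preimage, which has rank $r+1$ and determinant $\det\Gamma'$. Then $\Gamma$ is the kernel of a primitive vector of length $\det\Gamma/\det\Gamma'$ in the dual of $K_1$. All the minima of this dual are $O(1)$, so there are $O(D^{r+1}(\det\Gamma')^{-r})$ choices for $\Gamma$. The total is therefore
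\[
\ll D^{r+1}\sum_{H_{r+1}\ll X\ll D}X^{-r}\nu_r(K',X),
\]
where $X$ runs over powers of $2$. We insert the induction hypothesis. The term $1$ contributes $O(\Theta_{0,r+1})$. The other terms have order
\[
\Theta'(X)=\frac{X^{t-i}}{H_{i+1}^{t-r}H_{t+1}^{r-i}}\Bigl(\frac{X}{H_{r+1}}\Bigr)^{\ve_i}
\qquad(0\le i<r<t\le s-1).
\]
The exponent of $X$ in $X^{-r}\Theta'(X)$ is $t-i-r+\ve_i$, which is never zero. If it is negative, then the smallest $X$ dominates. In this case the contribution is $O(\Theta_{0,r+1})$, because
\[
\Theta'(H_{r+1})=\Bigl(\frac{H_{r+1}}{H_{i+1}}\Bigr)^{t-r}\Bigl(\frac{H_{r+1}}{H_{t+1}}\Bigr)^{r-i}
\le\Bigl(\frac{\lambda_{r+1}}{\lambda_{r+2}}\Bigr)^{(r-i)(t-r)}\le1.
\]
If it is positive, then $t-r\ge i$ and the largest $X$ dominates. The contribution is then $\ll D\,\Theta'(D)\le H_i\lambda_{i+1}^{r-t}\,\Theta_{i,t+1}\le\Theta_{i,t+1}$.
\end{proof}

\subsection*{Values of polynomials}

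In the next two results $k$ is an integer with $1\le k\le n$.

\begin{lemma}\label{lem:small}
Let $I$ be $[-1,1]$ or $\ZZ_p$, with its uniform probability measure. Let $f$ be a real or $p$-adic polynomial of degree at most $d$ in $k$ variables, whose largest coefficient has absolute value $1$. Then $\{\y\in I^k:|f(\y)|\le\eta\}$ has measure $O(\eta^{1/(dk)})$, uniformly in $p$.
\end{lemma}

\begin{proof}
Suppose that $k=1$ and that the set has measure $\mu>0$. Then it contains $d+1$ points with mutual distances at least $\mu/(2d)$, and Lagrange interpolation yields $1\ll\eta\mu^{-d}$. If $k>1$, view $f$ as a polynomial in $y_k$. One of its coefficients $f_0(y_1,\dots,y_{k-1})$ satisfies the assumptions of the lemma. Apply induction where $|f_0|\le\eta^{1-1/k}$, and the case of one variable elsewhere.
\end{proof}

We shall use the following form of Ekedahl's sieve \cite[Lemma 2.1]{BHB21}. Let $Z_1,\dots,Z_k,A,Q\ge2$ and put $Z=Z_1\cdots Z_k$. Suppose that $f_1,\dots,f_d\in\ZZ[y_1,\dots,y_k]$ have degree at most $d$, coefficients of size at most $A$, and no common factor in $\ZZ[\y]$. Then the number of $\y\in\ZZ^k$ with $|y_i|\le Z_i$, for which some prime $p>Q$ divides every $f_j(\y)$, is
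\begin{equation}\label{eq:eke}
\ll Z\log(ZA)\Bigl(\frac1{Q\log Q}+\frac1{\min_iZ_i}\Bigr).
\end{equation}

\begin{lemma}\label{lem:gcd}
Let $\ff=(f_1,\dots,f_d)$ be as above and let $P\ge3$. Assume that $\log(ZA)\ll P$ and $\min_iZ_i\ge P^{6dk}$. Let $\mathcal Z=\prod_i[-Z_i,Z_i]$ and $z\ge1$. Then for all but a proportion $O(z^{-2}+P^{-1})$ of the points $\y\in\mathcal Z\cap\ZZ^k$, we have $\ff(\y)\ne\bm0$ and
\[
\frac{|\ff(\y)|}{\gcd\ff(\y)}\ge P^{-dk-z}\sup_{\mathcal Z}|\ff|.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:small} to a rescaling of the component of $\ff$ with the largest supremum, and then apply Davenport's lemma. This shows that $|\ff(\y)|\le P^{-dk}\sup_{\mathcal Z}|\ff|$ for only a proportion $O(P^{-1})$ of the points. It remains to bound $g(\y)=\gcd\ff(\y)$. By \eqref{eq:eke}, the proportion for which $g(\y)$ has a prime factor $p>P^2$ is $O(P^{-1})$.

Let $\rho(q)$ be the density of the residue classes $\y\bmod q$ with $q\mid g(\y)$. This is a multiplicative function, and for $q\le P^{6dk}$ the proportion of our points with $q\mid g(\y)$ is $O(\rho(q))$. For each $p$, some $f_j$ is non-zero modulo $p$. Hence $\rho(p)\ll p^{-1}$, and Lemma~\ref{lem:small} gives $\rho(p^l)\ll p^{-l/(dk)}$. It follows that $\sum_{l\ge1}l\rho(p^l)\ll p^{-1}$.

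For $p\le P^2$, the least power $q$ of $p$ that exceeds $P^{3dk}$ has $q\le P^{6dk}$ and $\rho(q)\ll P^{-3}$. After discarding a further proportion $O(P^{-1})$, we therefore have $\log g(\y)=G(\y)$, where $G(\y)$ is the sum of $\log p$ over the prime powers $p^l\mid g(\y)$ with $p\le P^2$ and $p^l\le P^{3dk}$. The mean of $G(\y)^2$ over $\mathcal Z\cap\ZZ^k$ is
\[
\ll\Bigl(\sum_{p\le P^2}\sum_{l\ge1}\rho(p^l)\log p\Bigr)^2+\sum_{p\le P^2}\sum_{l\ge1}l\rho(p^l)(\log p)^2\ll(\log P)^2.
\]
Thus $G(\y)>z\log P$ for a proportion $O(z^{-2})$ of the points.
\end{proof}

\section{Geometry of the kernels}

Let $d\ge3$. For a subspace $U\subset\Qb^d$ of dimension $r$, put
\[
W_U=\{\x\in\Qb^n:M(\x)U=0\},
\]
and let $\delta(U)$ be the dimension of the space of $Y\in W^\perp$ whose rows lie in $U$. Since $\langle M,\bu\bv^\tr\rangle=\bu^\tr M\bv$, we have $\dim W_U=n-rd+\delta(U)$. We rewrite this as
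\begin{equation}\label{eq:dim}
\dim W_U=k_r+\delta(U)-\binom r2,\qquad
k_r=m+\binom{d-r+1}{2},\qquad m=n-\binom{d+1}{2}.
\end{equation}
If $U$ is defined over $\QQ$ we put $\Lambda_U=W_U\cap\ZZ^n$, and we abbreviate $\phi_{\Lambda_U}$ and $E_{\Lambda_U}$ to $\phi_U$ and $E_U$. A line $U$ will be denoted by a generator $\bv$. We call $U$ \emph{exceptional} if $2\le r\le d-1$ and $\delta(U)=\binom r2$.

\begin{hypothesis}\label{hyp}
We have $m\ge0$, and both $M$ and $M^\tr$ have the following properties.
\begin{enumerate}
\item[(i)] Every subspace $U\subset\Qb^d$ of dimension $r$, where $1\le r\le d-1$, has $\delta(U)\le\binom r2$.
\item[(ii)] Some $2$-dimensional subspace is not exceptional.
\item[(iii)] The sum of $(H(U)\det\Lambda_U)^{-1}$ over all exceptional $U$ defined over $\QQ$ converges.
\end{enumerate}
\end{hypothesis}

The case $r=1$ of (i) says that $W^\perp$ contains no matrix of rank $1$, which means that $M$ is $1$-generic in the sense of Eisenbud \cite{Eis}. We shall prove that \eqref{eq:main} holds under Hypothesis~\ref{hyp}.

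\subsection{Checking the hypothesis}

\begin{lemma}\label{lem:cubic}
The assumptions (1) and (2) of Theorem~\ref{thm:cubic} imply Hypothesis~\ref{hyp}. They hold if the curve $C:\det Y(\bt)=0$ is smooth.
\end{lemma}

\begin{proof}
A plane $U=\bw^\perp$ has $\delta(U)=\dim\{\bt:Y(\bt)\bw=\bm0\}$. Thus (2) is a restatement of (i) for $M$ and $M^\tr$. A matrix $Y(\bt)$ of rank $1$ gives a singular point of $C$, and a plane with $\delta(U)\ge2$ gives a line in $C$. This proves the second assertion.

Now assume (1) and (2). If $\bw^\perp$ is exceptional, then $\bw$ spans the kernel of $Y(\bt)$ for some $\bt\in C$. These $\bw$ therefore lie on a plane curve, which gives (ii). The same is true for $M^\tr$.

Suppose that $U=\bw^\perp$ is exceptional, with $\bw\in\ZZ^3$ primitive. Since $k_2=1$, the lattice $\Lambda_U$ has a single generator $\x$. The matrix $M(\x)$ is a non-zero integer multiple of $\bu\bw^\tr$ for some primitive $\bu$, and so $\det\Lambda_U\gg|\bu||\bw|$. Moreover, $\bu^\perp$ is exceptional for $M^\tr$, and it determines $\pm\x$. Hence $\pm\bw\mapsto\pm\bu$ is injective, and
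\[
\frac1{H(U)\det\Lambda_U}\ll\frac1{|\bu||\bw|^2}\le\frac1{|\bu|^3}+\frac1{|\bw|^3}.
\]
A plane curve has $O(D^2)$ rational points of height at most $D$, so (iii) follows.
\end{proof}

\begin{lemma}\label{lem:general}
If $d(d+1)/2\le n\le d^2$, then Hypothesis~\ref{hyp} holds for all integral $M$ in a non-empty Zariski open set.
\end{lemma}

\begin{proof}
By symmetry it is enough to verify (i)--(iii) for $M$, when $W^\perp$ is a general subspace of dimension $d^2-n$. Fix $U$ of dimension $r$ and put $j=\binom r2$. The conditions $\delta(U)\ge j$ and $\delta(U)\ge j+1$ on $W^\perp$ are Schubert conditions. When they are non-empty, their codimensions are $jk_r$ and $(j+1)(k_r+1)$. We compare these with the dimension $r(d-r)$ of the Grassmannian in which $U$ varies.

For $r=1$ we have $k_1+1>d-1$. For $3\le r\le d-1$ we have
\[
jk_r\ge r(d-r)\,\frac{(r-1)(d-r+1)}{4}\ge r(d-r).
\]
For $r=2$ we have $k_2-2(d-2)=m+(d-2)(d-5)/2$. This is non-negative unless $(d,n)$ is $(3,6)$ or $(4,10)$, when it equals $-1$. In every case $(j+1)(k_r+1)>r(d-r)$, so that (i) holds for general $W^\perp$. Furthermore, there are only finitely many exceptional subspaces, apart from the planes in the two special cases.

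If $(d,n)=(3,6)$, then a general $W^\perp$ contains an invertible matrix, and we apply Lemma~\ref{lem:cubic}. Let $(d,n)=(4,10)$, and let $\Gamma\subset\PP(W^\perp)=\PP^5$ be the locus of matrices of rank at most $2$. It contains no matrix of rank $1$, and for general $W^\perp$ it is a smooth curve by Bertini's theorem. Its normal bundle is $\mathcal K^\vee\otimes\mathcal C$, where $\mathcal K$ and $\mathcal C$ are the kernel and cokernel of the tautological map $\cO_\Gamma^4\to\cO_\Gamma(1)^4$. This bundle has determinant $\cO_\Gamma(8)$, so the canonical bundle of $\Gamma$ is $\cO_\Gamma(2)$. Every component therefore has genus at least $2$, and $\Gamma(\QQ)$ is finite by Faltings' theorem \cite{Fal}. The exceptional planes are the row spaces of points of $\Gamma$, and those defined over $\QQ$ come from $\Gamma(\QQ)$. This gives (ii) and (iii).
\end{proof}

\subsection{The lattices attached to a vector}\label{sec:vec}

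From here until the end of \S~\ref{sec:end} we assume Hypothesis~\ref{hyp}. As it is symmetric, everything that we prove for $M$ is also true for $M^\tr$. Put $k=k_1=n-d\ge3$.

Let $\Phi_{\bv}$ be the $d\times n$ matrix of the map $\x\mapsto M(\x)\bv$. By (i) it has rank $d$ for each non-zero $\bv\in\Qb^d$. Its maximal minors are thus forms of degree $d$ in $\bv$ with no common non-trivial zero. Let $J(\bv)$ be the Euclidean norm of the vector of these minors, and for primitive $\bv\in\ZZ^d$ let $\iota(\bv)$ be their greatest common divisor. Then $J(\bv)\asymp|\bv|^d$ by compactness, and $\iota(\bv)$ divides a fixed integer $\Delta\ge1$ by the Nullstellensatz. Hence $\Lambda_{\bv}$ has rank $k$ and
\begin{equation}\label{eq:det}
\det\Lambda_{\bv}=J(\bv)/\iota(\bv)\asymp|\bv|^d.
\end{equation}

By the corank of $\x$ we mean the corank of $M(\x)$. Let $K(\x)\subset\ZZ^d$ be the integer kernel of $M(\x)$ and put $h(\x)=\det K(\x)$. Define $h'(\x)$ in the same way for $M(\x)^\tr$.

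\begin{lemma}\label{lem:codim}
For every non-zero $\bv\in\Qb^d$, the space $W_{\bv}$ contains a vector of corank $1$. There is a non-zero form $G\in\ZZ[\bv]$ such that the vectors of corank at least $2$ have codimension at least $2$ in $W_{\bv}$ whenever $G(\bv)\ne0$.
\end{lemma}

\begin{proof}
Choose $\x\in W_{\bv}$ of least corank, and suppose that this corank is at least $2$. Take $\bw\in\ker M(\x)$ independent of $\bv$, and let $\bu\in\ker M(\x)^\tr$. As in Flanders' argument \cite{Fla}, we have $\bu^\tr M(\y)\bw=0$ for all $\y\in W_{\bv}$, since otherwise $M(\x+\lambda\y)$ would have larger rank for general $\lambda$. Hence there is a vector $\bu'$ with $\bu^\tr M(\y)\bw=\bu'^\tr M(\y)\bv$ identically in $\y$. In other words, $\bu\bw^\tr-\bu'\bv^\tr\in W^\perp$. Two independent choices of $\bu$ show that $\delta(\langle\bv,\bw\rangle)\ge2$, contrary to (i).

By (ii), the exceptional planes form a proper closed subset of a Grassmannian of dimension $2d-4$. We have $\dim W_U=n-2d+1$ for these planes, and $\dim W_U=n-2d$ for the others. The pairs $(\x,U)$ with $\x\in W_U$ and $\dim U=2$ thus have dimension at most $n-4$. Consequently the pairs $(\x,[\bv])$ with $\x\in W_{\bv}$ and $\cork\x\ge2$ have dimension at most $n-3=(d-1)+(k-2)$. The second assertion follows on projecting to $[\bv]\in\PP^{d-1}$.
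\end{proof}

\begin{lemma}\label{lem:adj}
Let $\bv\in\ZZ^d$ be primitive. In the coordinates given by any basis of $\Lambda_{\bv}$, there is a $d$-tuple $\ff_{\bv}$ of integral forms of degree $d-1$ such that $\adj M(\x)=\bv\ff_{\bv}(\x)^\tr$ on $W_{\bv}$. It has the following properties.
\begin{enumerate}
\item If $\x\in\Lambda_{\bv}$ has corank $1$, then $h'(\x)=|\ff_{\bv}(\x)|/\gcd\ff_{\bv}(\x)$.
\item If $G(\bv)\ne0$, then the components of $\ff_{\bv}$ have no non-constant common factor.
\item The greatest common divisor of all the coefficients of $\ff_{\bv}$ is $O(1)$.
\item The supremum of $|\ff_{\bv}|$ on the unit ball of $\RR\Lambda_{\bv}$ is $\gg|\bv|^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $W_{\bv}$ the columns of $\adj M(\x)$ are multiples of $\bv$, and its rows lie in $\ker M(\x)^\tr$. Since $\bv$ is primitive, this gives the existence of $\ff_{\bv}$ and (1). The zeros of $\ff_{\bv}$ are the vectors of corank at least $2$, so (2) follows from Lemma~\ref{lem:codim}.

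Cramer's rule, applied to each set of $d+1$ columns of $\Phi_{\bv}$, produces vectors $\bm c_j(\bv)$ of integral forms of degree $d$ that span $W_{\bv}$ for every $\bv\ne\bm0$. Expand $\adj M(\sum_jt_j\bm c_j(\bv))$ as a polynomial in the $t_j$. The coefficients are integral forms in $\bv$, and by Lemma~\ref{lem:codim} they have no common non-trivial zero. By the Nullstellensatz, their values at a primitive vector have bounded greatest common divisor. This implies (3), because $\bm c_j(\bv)\in\Lambda_{\bv}$. By compactness, their maximum at $\bv/|\bv|$ is $\gg1$, while the vectors $\bm c_j(\bv/|\bv|)$ are bounded. This implies (4).
\end{proof}

\section{Contribution from higher corank}\label{sec:deep}

Put
\[
a_r=\frac{d-r}{2},\qquad e_r=da_r+m=k_r+(r-1)a_r,
\]
so that $k=e_1>e_2>\dots>e_d=m$. Suppose that $\x\in\ZZ^n$ has corank $r$, where $1\le r\le d-1$. The matrix of minors of order $d-r$ of $M(\x)$ is then a non-zero integer multiple of the outer product of the primitive Pl\"ucker vectors of the column space and the row space. Hence $h(\x)h'(\x)\ll|\x|^{d-r}$, and we may fix $C_0\ge1$ such that
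\begin{equation}\label{eq:min}
\min\{h(\x),h'(\x)\}\le C_0|\x|^{a_r}.
\end{equation}
Define
\[
N_r(L)=\#\{\x\in\ZZ^n:|\x|\le L,\ \cork\x=r\},\qquad
R_r(L)=\sum_{\substack{|\x|\le L\\ \cork\x>r}}\nu_r(K(\x),C_0L^{a_r}),
\]
where the sum includes $\x=\bm0$. Counting pairs $(\x,U)$, we see that
\begin{equation}\label{eq:pairs}
\sum_{\substack{\dim U=r\\ H(U)\le C_0L^{a_r}}}\phi_U(L')\le N_r(L')+R_r(L)\qquad(0<L'\le L).
\end{equation}
This section is devoted to the following estimates.

\begin{proposition}\label{prop:deep}
Let $L\ge1$. Then $R_r(L)\ll L^{e_r}$ for $1\le r\le d-1$, and $N_r(L)\ll L^{e_r}$ for $2\le r\le d$.
\end{proposition}

Let $H_t(\x)\ge1$ be the product of the first $t$ successive minima of $K(\x)$. Along with the proposition we shall prove, for $2\le t\le d$, that
\begin{equation}\label{eq:moment}
\sum_{\substack{|\x|\le L\\ \cork\x\ge t}}H_t(\x)^{-j}\ll L^{e_t-ja_t}\qquad(j=0,1,\dots,t-1).
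\end{equation}
We use descending induction, treating $M$ and $M^\tr$ together. For $t=d$ only $\x=\bm0$ contributes, and \eqref{eq:moment} is trivial. Now fix $r$ with $1\le r\le d-1$, and assume \eqref{eq:moment} for all $t>r$.

\subsection{Treatment of \texorpdfstring{$R_r(L)$}{Rr(L)}}

Apply Lemma~\ref{lem:sub} with $D=C_0L^{a_r}$, dropping the factors $H_i$ and $H_r$, and then use \eqref{eq:moment} with $j=r-i$. This gives
\[
R_r(L)\ll L^{e_{r+1}}+\sum_{0\le i<r<t\le d}L^{(t-i+\ve_i)a_r+e_t-(r-i)a_t}.
\]
We have $ta_r+e_t-ra_t=e_r$, since $(d-r)a_t=(d-t)a_r$. The exponent in the sum is therefore $e_r-i(t-r)/2+\ve_ia_r$. As $\ve_0=0$ and $a_r/d<1/2$, it is at most $e_r$. Thus $R_r(L)\ll L^{e_r}$. If $r=1$ we are done, so suppose from now on that $r\ge2$.

\subsection{Treatment of \texorpdfstring{$N_r(L)$}{Nr(L)}}

By \eqref{eq:min}, each vector counted by $N_r(L)$ lies in a lattice $\Lambda_U$, formed with $M$ or with $M^\tr$, for which $\dim U=r$ and $H(U)\le C_0L^{a_r}$. These lattices have rank at most $k_r$, by \eqref{eq:dim} and (i). Combining \eqref{eq:scale0} with \eqref{eq:pairs}, we obtain
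\[
N_r(L)\le CT^{k_r}\bigl(N_r(L/T)+L^{e_r}\bigr)\qquad(L,T\ge1),
\]
where $C$ is independent of $L$ and $T$. Since $e_r>k_r$, we may fix $T\ge2$ with $CT^{k_r-e_r}\le\frac12$. The function $\psi(L)=N_r(L)L^{-e_r}$ then satisfies $\psi(L)\le\frac12\psi(L/T)+O(1)$ for $L\ge1$. It vanishes for $L<1$, and so it is bounded.

\subsection{Closing the induction}

It remains to prove \eqref{eq:moment} for $t=r$. The case $j=0$ follows from the bound for $N_r(L)$ and the induction hypothesis. Let $1\le j\le r-1$. By the case $j=0$, the vectors with $H_r(\x)>L^{a_r}$ make an acceptable contribution. Each $\x$ lies in some $\Lambda_U$ with $\dim U=r$ and $H(U)\le H_r(\x)$, so the other vectors contribute at most
\begin{equation}\label{eq:rest}
\sum_{\substack{\dim U=r\\H(U)\le L^{a_r}}}\frac{\phi_U(L)}{H(U)^j}.
\end{equation}
Consider a dyadic range $D/2<H(U)\le D$ with $1\le D\le L^{a_r}$, and put $L_0=D^{1/a_r}$. The rank of $\Lambda_U$ is $k_r$ if $U$ is exceptional, and at most $k_r-1$ otherwise. Hence \eqref{eq:scale0} and \eqref{eq:scale1} give
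\[
\phi_U(L)\ll\Bigl(\frac L{L_0}\Bigr)^{k_r-1}\phi_U(L_0)+\bm1_{U\text{ exceptional}}\,\frac{L^{k_r}}{\det\Lambda_U}.
\]
By (iii), the second term contributes $O(L^{k_r})$ to the whole of \eqref{eq:rest}, and $k_r\le e_r-ja_r$. By \eqref{eq:pairs} and the two bounds just proved, the sum of $\phi_U(L_0)$ over the dyadic range is $O(L_0^{e_r})$. The first term thus contributes $O(L^{k_r-1}D^{r-1-j+1/a_r})$ from this range. The exponent of $D$ is positive, so the sum over all ranges is
\[
\ll L^{k_r+(r-1-j)a_r}=L^{e_r-ja_r}.
\]
This establishes \eqref{eq:moment} for $t=r$, and with it Proposition~\ref{prop:deep}.

\section{Contribution from small kernels}

We turn to vectors of corank $1$. Write $a=a_1=(d-1)/2\ge1$, and let $\cV(V)$ be the set of primitive $\bv\in\ZZ^d$ with $|\bv|\le V$, taken up to sign. Our aim here is an asymptotic formula for the vectors whose kernel has small height.

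\begin{proposition}\label{prop:small}
Let $B\ge2$ and $1\le V\le B^a$. The number of $\x\in\ZZ^n$ of corank $1$ with $\|\x\|\le B$ and $h(\x)\le V$ is
\[
\sigma_\infty\Sg\,B^k\log V+O\bigl(B^k+B^{k-1}V^{1/a}\log B\bigr).
\]
\end{proposition}

We begin with an upper bound of the correct order, which we then feed back into the lattice point count.

\begin{lemma}\label{lem:upper}
For $L\ge1$ we have $N_1(L)\ll L^k\log2L$. Moreover, if $1\le V\le L^a$, then
\[
\sum_{\bv\in\cV(V)}E_{\bv}(L)\ll L^{k-1}V^{1/a}\log2L.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:scale1} and \eqref{eq:det}, for any $T\ge1$ we have
\begin{equation}\label{eq:one}
\phi_{\bv}(L)\ll\frac{L^k}{|\bv|^d}+T^{k-1}\phi_{\bv}(L/T).
\end{equation}
Sum this over $\bv\in\cV(C_0L^a)$, for both $M$ and $M^\tr$. In view of \eqref{eq:min}, \eqref{eq:pairs} and Proposition~\ref{prop:deep}, we find that
\[
N_1(L)\ll L^k\log2L+T^{k-1}\bigl(N_1(L/T)+L^k\bigr).
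\]
If $T$ is a large enough constant, then $\psi(L)=N_1(L)L^{-k}$ satisfies $\psi(L)\le\frac12\psi(L/T)+O(\log2L)$. The first claim follows by iteration. For the second, put $L_0=V^{1/a}$. Then \eqref{eq:scale1} and \eqref{eq:pairs} bound the sum by $O((L/L_0)^{k-1}(N_1(L_0)+R_1(L_0)))$, which is satisfactory.
\end{proof}

\begin{lemma}\label{lem:const}
We have $0<\sigma_\infty\Sg<\infty$, and $(1-p^{-1})\sigma_p=1-p^{-d}$ for every prime $p$ that divides no $\iota(\bv)$. Furthermore, for $V\ge1$,
\[
\sum_{\bv\in\cV(V)}\frac{\vol(\mathcal B\cap\RR\Lambda_{\bv})}{\det\Lambda_{\bv}}=\sigma_\infty\Sg\log V+O(1).
\]
\end{lemma}

\begin{proof}
For real $\bv\ne\bm0$ put $\omega_\infty(\bv)=\vol(\mathcal B\cap\ker\Phi_{\bv})/J(\bv)$. For $p$-adic $\bv\ne\bm0$, let $\omega_p(\bv)^{-1}$ be the largest $p$-adic absolute value of a maximal minor of $\Phi_{\bv}$. These functions are positive, and they are multiplied by $|\lambda|^{-d}$ when $\bv$ is multiplied by $\lambda$. By \eqref{eq:det} the summand is $\omega_\infty(\bv)\iota(\bv)$. Here $\iota(\bv)=\prod_p\omega_p(\bv)$ divides $\Delta$, and so depends only on $\bv\bmod\Delta$.

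The function $\omega_\infty$ is Lipschitz on the unit sphere $S^{d-1}$, since the kernels at two nearby points $\bv,\bv'$ are related by a linear map $1+O(|\bv-\bv'|)$. For $X\ge1$, its sum over the vectors $0<|\bv|\le X$ in a residue class modulo $\Delta$ is therefore $\Delta^{-d}(\int_{S^{d-1}}\omega_\infty)\log X+O(1)$. By M\"obius inversion, the sum in the lemma is $(\gamma_\infty\prod_p\gamma_p)\log V+O(1)$, where
\begin{align*}
\gamma_\infty&=\frac12\int_{S^{d-1}}\omega_\infty=\int_{\RR^{d-1}}\omega_\infty(\bw,1)\,d\bw,\\
\gamma_p&=\int_{\ZZ_p^d\setminus p\ZZ_p^d}\omega_p(\bv)\,d\bv=(1-p^{-1})\int_{\QQ_p^{d-1}}\omega_p(\bw,1)\,d\bw.
\end{align*}
The second equality in each line comes from homogeneity. These numbers are finite and positive, and $\gamma_p=1-p^{-d}$ if $p$ divides no $\iota(\bv)$.

It remains to identify the integrals over $\bw$ with $\sigma_\infty$ and $\sigma_p$. If $\x$ has corank $1$, then $\adj M(\x)=\bv\bu^\tr$ with $\bu,\bv\ne\bm0$, and $\partial F/\partial x_i=\bu^\tr M_i\bv$. By (i) these derivatives do not all vanish. Hence the non-singular zeros of $F$ are precisely the vectors of corank $1$.

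Put $\bv=(\bw,1)$ and $(g_1,\dots,g_d)=M(\x)\bv$. Consider the Leray form $d\x\,d\bw/(dg_1\cdots dg_d)$ on the variety $g_1=\dots=g_d=0$. If we integrate it first over $\x\in\mathcal B$, or over $\x\in\ZZ_p^n$, we obtain $\omega_\infty(\bw,1)$ or $\omega_p(\bw,1)$. On the other hand, projection to $\x$ identifies this variety with the non-singular zeros of $F$, up to sets of measure zero. Near a point of corank $1$, choose $i$ such that the minor $D$ of $M(\x)$ obtained by deleting row $i$ and column $d$ is non-zero. The functions $g_j$ with $j\ne i$ have Jacobian $\pm D$ with respect to $\bw$, and where they vanish we have $g_i=\pm F/D$ by Cramer's rule. Our form is therefore $\pm d\x/dF$. It follows that $\gamma_\infty=\sigma_\infty$ and $\gamma_p=(1-p^{-1})\sigma_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Sum \eqref{eq:dav} over the lattices $\Lambda_{\bv}$ with $\bv\in\cV(V)$, taking $L=B$. Each vector that we wish to count occurs once. The vectors of corank at least $2$ contribute at most $R_1(B)\ll B^k$. Now apply Lemmas~\ref{lem:upper} and~\ref{lem:const}.
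\end{proof}

\section{Endgame with both kernels}\label{sec:end}

In this section we prove the result from which the statements in the introduction will follow.

\begin{theorem}\label{thm:hyp}
Hypothesis~\ref{hyp} implies that $0<\sigma_\infty\Sg<\infty$ and that \eqref{eq:main} holds.
\end{theorem}

Let $B$ be large, and set
\[
P=\log B,\qquad V=(BP^{-10dk})^a.
\]
Proposition~\ref{prop:small} counts the vectors with $h(\x)\le V$, and likewise those with $h'(\x)\le V$. We must control the vectors that are counted twice and those that are not counted at all.

\subsection{Two small kernels}

\begin{lemma}\label{lem:both}
Let $BP^{-2}\le L\le B$. There are $O(L^k\log P)$ vectors $\x\in\ZZ^n$ of corank $1$ with $|\x|\le L$, $h(\x)\le V$ and $h'(\x)\le C_0B^a$.
\end{lemma}

\begin{proof}
Each such vector lies in $\Lambda_{\bv}$ for some $\bv\in\cV(V)$. Since $V\le L^a$, Lemma~\ref{lem:upper} gives
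\begin{equation}\label{eq:skew}
\sum_{\bv\in\cV(V)}E_{\bv}(L)\ll L^kP^{3-10dk}.
\end{equation}
If $\lambda_k(\Lambda_{\bv})>LP^{-6dk}$, then $\phi_{\bv}(L)\ll P^{6dk}E_{\bv}(L)$. These $\bv$ therefore contribute $O(L^k)$. The form $G$ of Lemma~\ref{lem:codim} has $O(X^{d-1})$ zeros with $|\bv|\le X$. By \eqref{eq:scale1}, \eqref{eq:det} and \eqref{eq:skew}, its zeros also contribute $O(L^k)$.

Fix one of the remaining $\bv$ and take coordinates with respect to a reduced basis of $\Lambda_{\bv}$. The ball $|\x|\le L$ in $\RR\Lambda_{\bv}$ lies in a box $\mathcal Z=\prod_i[-Z_i,Z_i]$ with $Z_i\asymp L/\lambda_i$ and $P^{6dk}\le Z_i\ll B$. This box contains $O(L^k|\bv|^{-d})$ integer points. Let $\ff$ be $\ff_{\bv}$ divided by the greatest common divisor of its coefficients. The coefficients of $\ff$ are $O(B^{d-1})$, because the basis vectors have length $O(B)$. By Lemma~\ref{lem:adj}, the components of $\ff$ have no common factor and $\sup_{\mathcal Z}|\ff|\gg L^{2a}/|\bv|$.

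We apply Lemma~\ref{lem:gcd} with $z=1+\log(V/|\bv|)/\log P$. Outside a proportion $O(z^{-2}+P^{-1})$ of the box, we obtain
\[
h'(\x)\gg\frac{P^{-dk-z}L^{2a}}{|\bv|}=\frac{P^{-dk-1}L^{2a}}{V}\ge B^aP^{(10dk-4)a-dk-1}\ge B^aP.
\]
For large $B$ this is incompatible with $h'(\x)\le C_0B^a$. Summing over the ranges $|\bv|\asymp2^{-j}V$, we conclude that the remaining $\bv$ contribute
\[
\ll L^k\sum_{0\le j\ll P}\Bigl(\Bigl(1+\frac j{\log P}\Bigr)^{-2}+\frac1P\Bigr)\ll L^k\log P.\qedhere
\]
\end{proof}

\subsection{Two large kernels}

Let $N^\flat(L)$ be the number of $\x\in\ZZ^n$ of corank $1$ with $|\x|\le L$ and $\min\{h(\x),h'(\x)\}>V$. Note that $V$ is tied to $B$, and does not vary with $L$.

\begin{lemma}\label{lem:neither}
We have $N^\flat(B)\ll B^k\log P$.
\end{lemma}

\begin{proof}
Let $BP^{-2}\le L\le B$ and $T\ge1$. By \eqref{eq:min} and \eqref{eq:one}, the vectors with $h(\x)\le h'(\x)$ contribute to $N^\flat(L)$ at most
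\[
\sum_{V<|\bv|\le C_0L^a}\phi_{\bv}(L)\ll L^k\log P+T^{k-1}\sum_{V<|\bv|\le C_0L^a}\phi_{\bv}(L/T),
\]
where $\bv$ runs over primitive vectors up to sign. The last sum counts pairs $(\x,\bv)$. There are at most $R_1(L)\ll L^k$ pairs in which $\x$ has corank at least $2$. There are at most $N^\flat(L/T)$ in which $\x$ has corank $1$ and $h'(\x)>V$. In the remaining pairs $h'(\x)\le V$ and $h(\x)\le C_0B^a$, and Lemma~\ref{lem:both} for $M^\tr$ bounds their number by $O(L^k\log P)$.

The vectors with $h(\x)>h'(\x)$ are handled symmetrically. Thus $\psi(L)=N^\flat(L)L^{-k}$ satisfies
\[
\psi(L)\le CT^{-1}\psi(L/T)+CT^{k-1}\log P,
\]
for a constant $C\ge2$ that is independent of $B$, $L$ and $T$. Take $T=C^2$, and let $j$ be the least integer with $T^j>P^2$. Starting from $L=B$ and iterating $j$ times, we get
\[
\psi(B)\ll\log P+T^{-j/2}\psi(BT^{-j})\ll\log P,
\]
since $T^{-j/2}<P^{-1}$, and $\psi(BT^{-j})\ll P$ by Lemma~\ref{lem:upper}.
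\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyp}}

By Proposition~\ref{prop:deep}, the vectors of corank at least $2$ contribute $O(B^{e_2})=O(B^{k-d/2})$ to $N(B)$. We apply Proposition~\ref{prop:small} to $M$ and to $M^\tr$. The constant $\sigma_\infty\Sg$ is the same in the two cases, since it depends only on $F$. Inclusion--exclusion, together with Lemmas~\ref{lem:both} and~\ref{lem:neither}, now yields
\[
N(B)=2\sigma_\infty\Sg\,B^k\log V+O(B^k\log P).
\]
As $2\log V=(d-1)\log B+O(\log P)$, this is \eqref{eq:main}. The assertion about $\sigma_\infty\Sg$ is part of Lemma~\ref{lem:const}. \qed

\section{Final remarks}

\subsection{Proof of the main results}

Theorems~\ref{thm:general} and~\ref{thm:cubic} follow on combining Theorem~\ref{thm:hyp} with Lemmas~\ref{lem:general} and~\ref{lem:cubic}, respectively.

\begin{proof}[Proof of Corollary~\ref{cor:BMW}]
By assumption there are distinct $\theta,\theta'\in\QQ^\times$ with $\theta+\theta'=c_2$ and $\theta\theta'=1/c_1$. Put
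\[
M=\begin{pmatrix}c_1x_1&y_3&y_2\\ y_3&x_2&\theta y_1\\ y_2&\theta'y_1&x_3\end{pmatrix},\qquad
Y(\bt)=\begin{pmatrix}0&t_3&-t_2\\ -t_3&0&\theta't_1\\ t_2&-\theta t_1&0\end{pmatrix}.
\]
Then $\det M=-F$, and $Y(\bt)$ parameterises $W^\perp$. We may clear the denominators of $M$, since by the product formula $\sigma_\infty\Sg$ is unchanged when $F$ is multiplied by a non-zero rational number.

We have $\det Y(\bt)=(\theta'-\theta)t_1t_2t_3\ne0$. Moreover, $\bu^\tr Y(\bt)\bw$ is a linear combination, with non-zero coefficients, of the six monomials $t_iu_jw_l$ with $\{i,j,l\}=\{1,2,3\}$. Specialise one argument to a vector whose $i$th coordinate is non-zero. In the resulting $3\times3$ matrix, deleting row $i$ and column $i$ leaves an antidiagonal matrix with non-zero antidiagonal entries. Hence Theorem~\ref{thm:cubic} applies.

If $(c_1,c_2)=(-1,0)$ we may take $(\theta,\theta')=(1,-1)$. The same argument then shows that $Y(\bt)$ never has rank $1$ modulo any prime. Thus $\iota(\bv)=1$ for all primitive $\bv$, and Lemma~\ref{lem:const} gives $\Sg=1/\zeta(3)$.
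\end{proof}

\subsection{Comparison with the conjecture}\label{sec:peyre}

Assume Hypothesis~\ref{hyp}, let $X\subset\PP^{n-1}$ be the hypersurface $F=0$, and let
\[
\widetilde X=\{([\x],[\bv])\in\PP^{n-1}\times\PP^{d-1}:M(\x)\bv=\bm0\}.
\]
This is a $\PP^{k-1}$-bundle over $\PP^{d-1}$, and the dimension count in Lemma~\ref{lem:codim} shows that $\widetilde X\to X$ is a small resolution. The Picard group is freely generated by the hyperplane classes $\xi$ and $\eta$ of the two factors. By adjunction $-K_{\widetilde X}=k\xi$, so that $\|\x\|^k$, for primitive $\x$, is an anticanonical height. By \eqref{eq:main}, Proposition~\ref{prop:deep} and M\"obius inversion, the number of smooth rational points of $X$ with anticanonical height at most $B$ is
\begin{equation}\label{eq:peyre}
\frac{(d-1)\,\sigma_\infty\Sg}{2k\,\zeta(k)}\,B\log B+O(B\log\log B).
\end{equation}
The exponents are those predicted for Picard rank $2$.

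Peyre's constant \cite{Pey} is $\alpha\beta\tau_\infty\prod_p(1-p^{-1})^2\tau_p$, and $\beta=1$ because the Galois action on the Picard group is trivial. The resolution built from $M^\tr$ is isomorphic to $\widetilde X$ in codimension $1$. The identity $\adj M(\x)=\bv\bu^\tr$ shows that its projection to $\PP^{d-1}$ is given by the class $(d-1)\xi-\eta$. This class and $\eta$ are effective and not big, so they generate the effective cone. Hence
\[
\alpha=\int_0^\infty\int_0^{(d-1)s}e^{-ks}\,dt\,ds=\frac{d-1}{k^2}.
\]
The Tamagawa measures are induced by the Leray form. Integrating along the fibres of the affine cone gives $\tau_\infty=k\sigma_\infty/2$ and $\tau_p=(1-p^{-k})(1-p^{-1})^{-1}\sigma_p$. The predicted constant is thus exactly the one in \eqref{eq:peyre}.

\subsection{Limits of the method}

A matrix of corank $1$ is a product of a $d\times(d-1)$ matrix and a $(d-1)\times d$ matrix. Our problem can therefore be viewed as a system of $R=d^2-n$ bilinear equations in $2d(d-1)$ variables. The condition $n\ge d(d+1)/2$ says that there are at least $4R$ variables, which is the square-root barrier for $R$ quadratic equations. We obtain no asymptotic formula for smaller $n$, and in particular none for determinantal cubic threefolds.

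The argument also needs both kernel fibrations to be defined over $\QQ$. It does not apply to \eqref{eq:BMW} when $c_1(c_1c_2^2-4)$ is not a square. Finally, we do not obtain a secondary term of order $B^{n-d}$, since Lemmas~\ref{lem:both} and~\ref{lem:neither} are only upper bounds.

\end{document}
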